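\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\title{Nef cones of odd dimensional Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

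\begin{document}

\begin{abstract}
We prove Morrison's cone conjecture for a Calabi-Yau manifold of any odd dimension and any Picard number, provided that its fibrations behave as the Kawamata-Morrison conjecture predicts. The proviso holds when all fibrations have abelian or K3 fibres. If there is no fibration and the manifold is not birational to a torus quotient, then the nef cone is rational polyhedral and the automorphism group is finite. The main point is that an irrational boundary ray produces either a fibration or a splitting of the tangent bundle, unless its numerical dimension is half of the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Varieties are defined over $\mathbf C$. A \emph{Calabi-Yau manifold} is a simply connected smooth projective variety $X$ of dimension $n\ge3$ with $K_X\sim0$ and $h^0(\Omega_X^k)=0$ for $0<k<n$. Oguiso \cite{Og14} found that $\Aut(X)$ is finite when $n$ is odd and $\rho(X)=2$. For $n=3$ he asked, following Sano, whether the nef cone is then rational. This paper concerns the general problem behind that result.

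\begin{question}
What does oddness of the dimension imply for the nef cone of a Calabi-Yau manifold of arbitrary Picard number?
\end{question}

In every dimension one expects the following \cite{Mo93, Ka97}.

\begin{conjecture}\label{cone}
The action of $\Aut(X)$ on $\Nef^e(X)=\Nef(X)\cap\Eff(X)$ has a rational polyhedral fundamental domain. Moreover, $\Nef^e(X)$ is the convex hull of the rational nef classes.
\end{conjecture}

For $\rho(X)=2$ and infinite $\Aut(X)$, see \cite{LP13}. The survey \cite{LOP18} describes other classical cases, and Wilson's use of $c_2$ on the boundary of the nef cone. Recently Xu \cite{Xu26} deduced the cone conjecture for rationally connected klt Calabi-Yau pairs from abundance. For Calabi-Yau manifolds, he records it as open even in dimension three.

A \emph{fibration} of $X$ is a surjective morphism $f:X'\to Y$ with connected fibres, where $X'$ is a minimal model of $X$, $Y$ is normal and projective, and $0<\dim Y<n$. We identify fibrations that define the same subfield of $\mathbf C(X)$. Consider two conditions:
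\begin{enumerate}
\item[(A)] There are finitely many fibrations modulo $\Bir(X)$.
\item[(B)] For each fibration, the generic fibre $X'_\eta$ has a cone $\Pi_\eta$, spanned by finitely many movable divisors, whose translates under $\Bir(X'_\eta)$ contain all big movable classes.
\end{enumerate}
Kawamata's movable cone conjecture predicts both. Neither says anything about irrational boundary rays, and both are empty when there is no fibration. Our main result is that, in odd dimension, nothing more is needed.

\begin{theorem}\label{main}
Let $X$ be a Calabi-Yau manifold of dimension $n$ satisfying {\rm(A)} and {\rm(B)}.
\begin{enumerate}
\item If $n$ is odd, then Conjecture (\ref{cone}) holds for $X$.
\item If $n$ is even, then it holds as soon as every nef class of numerical dimension $n/2$ is effective.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor1}
Let $X$ be an odd dimensional Calabi-Yau manifold. Suppose that the general fibre of every fibration is an abelian variety or a K3 surface, as happens when every fibration has relative dimension at most two. Then Conjecture (\ref{cone}) holds for $X$.
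\end{corollary}

There is no condition on the Picard number, on flops or on exceptional divisors. The hypothesis is automatic for $n=3$, so the Oguiso-Sano question is included. Below, a \emph{torus quotient} is a quotient of an abelian variety by a finite group acting freely in codimension one.

\begin{corollary}\label{cor2}
Let $X$ be an odd dimensional Calabi-Yau manifold which has no fibration and is not birational to a torus quotient. Then every non-zero nef $\R$-divisor class is big, $\Nef(X)$ is rational polyhedral, and $\Aut(X)$ is finite. If $\rho(X)\ge2$, then $X$ contains a rational curve.
\end{corollary}

To prove the theorem we approach a boundary class $x$, of numerical dimension $\nu$, along $x+tH$. If the Seshadri constant at a very general point becomes small compared with $\vol^{1/n}$, a fibration appears (Section 3). Otherwise it has size $t^{(n-\nu)/n}$, whereas $c_2$ is naturally measured at the scale $t^{1/2}$. For $\nu\ne n/2$ this mismatch yields very many symmetric tensors (Section 4). A Frobenius argument then splits the tangent bundle of a birational contraction (Section 5). We conclude in Section 6.

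The determinant argument of Lemma (\ref{frob}) is adapted from the proof of non-vanishing in \cite{Op26}; see also \cite{Su26}. The passage from a gap between Seshadri-type invariants to a fibration goes back to \cite{EKL95, Na03, HK03}. The use of Dirichlet domains is due to Sterk and Looijenga \cite{Lo14}.

We rely on several recent preprints: good minimal models \cite{Op26}, Xu's theorem, termination with big boundary \cite{Ha26}, and boundedness of fibrations \cite{EFGMS25, JJZ25}. We do not prove the full conjecture. Conditions (A) and (B) in general, the case $\nu=n/2$, and the movable cone are not settled here.

\section{Preliminaries.}

Fix $X$ satisfying (A) and (B). Let $\Gamma$ be the image of $\Bir(X)$ in the linear group of the real N\'eron-Severi space $N^1(X)$, and fix a norm on this space. For classes, $D\le D'$ means that $D'-D$ is pseudo-effective.

Many arguments concern sequences. We suppress the index and pass to subsequences freely. The symbols $\lesssim$ and $\asymp$ allow positive constants independent of the index, and $o(1)$ refers to the same index.

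By \cite{Op26}, klt pairs with pseudo-effective log canonical divisor have good minimal models. We use three standard consequences for $\Q$-factorial klt Calabi-Yau pairs:
\begin{itemize}
\item effective nef $\R$-divisors are semi-ample;
\item an effective divisor of Iitaka dimension zero can be contracted;
\item a cone spanned by finitely many effective divisors is a finite union of rational polyhedral Mori chambers.
\end{itemize}
A subset of $N^1(X)$ is \emph{tame} if it lies in $\Gamma\Pi$ for a cone $\Pi$ spanned by finitely many effective divisors. Compact subsets of the big cone are tame.

A \emph{contraction} of $X$ is a normal $\Q$-factorial projective variety $V$ with a birational map $X\dashrightarrow V$ that extracts no divisor. Then $V$ is canonical and $K_V\sim0$. A \emph{test curve} on $V$ is a general complete intersection curve of high degree on the ample model of a big $\Q$-divisor. It lies in $V^{\rm reg}$ and avoids any given subset of codimension two. By the theorems of Miyaoka and Mehta-Ramanathan, $T_V$ is semistable of degree zero on it. A class is pseudo-effective if and only if it is non-negative on all test curves, by the orthogonality argument of \cite{BDPP13}.

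\begin{lemma}\label{finite}
A set of movable divisors $D$ on $X$, for which the pairs $(X,D)$ are birational to the members of a finite type family of pairs, has finitely many classes modulo $\Gamma$. The same holds for the positive parts of big integral divisors of bounded volume.
\end{lemma}

\begin{proof}
After stratification, finite base change, resolution and a relative minimal model program, the relevant members are terminal minimal models. Hence they are isomorphic to $X$ in codimension one. Such members are covered by finitely many trivial families \cite[Theorem 2.8]{Xu26}, and in each of these the divisor takes finitely many numerical classes.

For the second assertion, the ample models form a bounded polarized family by \cite[Theorem 1.5, Corollary 1.6]{Bi23}. Apply the first assertion to a fixed very ample multiple.
\end{proof}

Fix an integral linear form $\phi$ that is positive on $\Nef(X)\setminus\{0\}$. For $G\subset\Aut(X)$ put
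$$\mathfrak D(G)=\{z\in\Nef(X)\mid \phi(z)\le\phi(gz)\text{ for all }g\in G\},\qquad \mathfrak D=\mathfrak D(\Aut(X)).$$
If $z$ is ample, a bound on $\phi(gz)$ leaves finitely many possibilities for the action of $g$ on $N^1(X)$. So the translates of the closed convex cone $\mathfrak D(G)$ cover the ample cone.

\begin{lemma}\label{dirichlet}
Let $S\subset\mathfrak D(G)$ consist of ample classes.
\begin{enumerate}
\item If $S\subset G\Pi$, where $\Pi$ is spanned by finitely many effective nef divisors $D_j$, then $S$ lies in finitely many translates of $\Pi$.
\item If $G=\Aut(X)$ and $S$ is tame, then $S$ lies in a rational polyhedral subcone of $\Nef^e(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $z\in S$ as $g\sum_{j\in J}\lambda_jD_j$ with all $\lambda_j>0$. The vector $(\phi(gD_j))_{j\in J}$ is minimal, for the product order, among the vectors $(\phi(g'D_j))_{j\in J}$ with $g'\in G$. By Dickson's lemma there are finitely many minimal vectors. Since $\sum_JD_j$ is ample, finitely many $g$ suffice.

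(2) A cone witnessing tameness meets finitely many $\Gamma$-translates of the ample cone. It meets the closure of each in a rational polyhedral cone. A birational map that preserves the ample cone is an automorphism, so (1) applies.
\end{proof}

Next we recall the successive minima of \cite{AI20}. Let $L$ be a big $\Q$-divisor on a smooth projective variety $Z$ of dimension $d$, and let $o$ be a very general point. Let $B_o(s)$ be the common zero set of the sections of $mL$, for all $m$, that vanish at $o$ to order greater than $sm$. Put
$$s_j=s_j(L)=\inf\{s\mid \dim_oB_o(s)\ge j\}.$$
Ambro and Ito prove that $s_1$ is the asymptotic order of jet separation at $o$, and that
\begin{equation}\label{AI}
s_1\cdots s_d\le\vol(L)\le d!\,s_1\cdots s_d .
\end{equation}
The number $s_d$ is the \emph{width} $w(L)$, the supremum of the multiplicities at $o$ of effective divisors $\Q$-linearly equivalent to $L$. The width makes sense for any $\Q$-effective Weil divisor. For nef $L$, the number $s_1$ is the Seshadri constant, so every $k$-dimensional subvariety $F$ satisfies
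\begin{equation}\label{sesh}
L^k\cdot F\ge s_1^k\,{\rm mult}_oF .
\end{equation}
These invariants are homogeneous and monotone. For a real class, the statements below are applied to a sufficiently close rational class.

We also need the differentiation lemma \cite{EKL95, AI20}. It says that a section of $mL$ of order $s'm$ at $o$ has order at least $(s'-s)m$ along each component of $B_o(s)$ through $o$.

\begin{lemma}\label{gap}
Consider a sequence $(Z,L)$ with $s_{k+1}/s_k\to\infty$.
\begin{enumerate}
\item There is a foliation $\cF$ with algebraic leaves $F$ of dimension $k$, such that $B_o(s)=F$ near $o$ for $2s_k\le s\le s_{k+1}/2$. A curve through $o$ that is not in $F$ has $L$-degree at least $s_{k+1}/2$.
\item Let $A$ be nef on a higher model, with $L-A$ effective and $\vol(A)\gtrsim\vol(L)$. Then $A^k\cdot F\lesssim s_1\cdots s_k$.
\item Let $C$ be a smooth curve through $o$ along which $\cF$ is regular, and suppose that the slopes of $\Omega_Z|_C$ lie in $[-\eta,\eta]$. Then the normal sheaf $\cN$ of $\cF$ satisfies
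$$s_{k+1}\deg\cN|_C\lesssim L\cdot C+s_d\,\eta .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $F$ be a $k$-dimensional component of $B_o(2s_k)$ through $o$, and let $o'\in F$ be very general. By differentiation, $B_{o'}(s)\subset B_o(s+2s_k)$. The latter set has $F$ as a component, so it equals $F$ near $o'$. By dimension, $B_{o'}(s)=F$ near $o'$. Thus these subvarieties are the fibres of a rational map to the Chow variety. The last assertion follows by intersecting with a divisor that does not contain the curve.

(2) We have $s_j(A)\le s_j(L)$, so $s_j(A)\asymp s_j(L)$ by (\ref{AI}). Hence $A$ defines the same foliation. Choose successively divisors $D_d,\dots,D_{k+1}\sim_\Q A$ with ${\rm mult}_FD_j\gtrsim s_j$, such that $D_j$ contains none of those components of $D_d\cap\dots\cap D_{j+1}$ which contain $F$. This is possible because these components have dimension $j$. As $A$ is nef, we may discard the other components, and we get $A^d\gtrsim(A^k\cdot F)s_{k+1}\cdots s_d$. Now use (\ref{AI}).

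(3) After a finite base change, with degrees normalized accordingly, choose a complete flag of subbundles of $\Omega_Z|_C$ that passes through $\cN^\vee$. We may arrange that its quotients $M_i$ have degrees $\mu_i$ arbitrarily close to the slopes of $\cN^\vee|_C$ and of $\cF^\vee|_C$.

Filter $H^0(mL)\otimes\cO_C$ by the order of vanishing at the moving point, and then by the leading monomial for this flag. The graded pieces have rank one and embed in $mL\otimes\bigotimes M_i^{a_i}$. Their degrees add up to zero. Therefore
$$L\cdot C+\textstyle\sum b_i\mu_i\ge0,$$
where $b$ is the barycentre of the associated Okounkov body. By convexity, $b_i$ is comparable to the maximum $\lambda_i$ of the $i$-th coordinate on this body.

For $v\in T_oZ$, let $s(v)$ be the supremum of $\deg_v(P)/m$. Here $P$ runs over the leading forms at $o$ of sections of $mL$, and $\deg_v$ is the degree in the direction $v$. This function is subadditive. By differentiation it is at most $s$ on the tangent cone of $B_o(s)$. So $T_oZ$ has a complete flag $U_\bullet$ with $U_k=T_oF$ and $s(v)\lesssim s_j$ on $U_j$.

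A basis adapted to both flags gives $\lambda_i\lesssim s_{\pi(i)}$ for a permutation $\pi$, with $\pi(i)>k$ exactly for the conormal indices. Since $\prod\lambda_i\gtrsim\vol(L)$, (\ref{AI}) forces $b_i\asymp s_{\pi(i)}$.

Put $e=\deg\cN|_C$, which we may assume positive. Up to arbitrarily small errors, the conormal $\mu_i$ are at most $\eta$ and have sum $-e$, while the others are at most $e+2d\eta$. Thus $s_{k+1}e\lesssim L\cdot C+s_d\eta+s_ke$, and the last term can be absorbed.
\end{proof}

\begin{lemma}\label{jets}
There is a constant $M$, depending only on $n$, with the following property. If $L$ is an ample $\Q$-divisor on $X$ and $s_1(L)\ge M$, then $\Sym^k\Omega_X(kL)$ is generically generated for sufficiently divisible $k$.
\end{lemma}

\begin{proof}
A point of $\mathbf P(\Omega_X)$ is a hyperplane in a cotangent space. Let $\xi$ be the tautological quotient. Give weight $3$ to local coordinates in the hyperplane and weight $2$ to the remaining coordinate. The resulting filtration of the local ring does not depend on the coordinates. Jets of weight at most $l$ thus form a vector bundle $Q$ on $\mathbf P(\Omega_X)$. As $K_X\sim0$, averaging exponents gives
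$$\frac{c_1(Q)}{{\rm rank}\,Q}=\Big(\frac{l}{2(n+1)}-\frac{l}{3(n+1)}+O(1)\Big)\xi .$$
For $l=Mm$ and $m$ large, $Q(mL)$ is generated by $H^0(mL)$ over a dense open subset of $X$. Hence so is its determinant. If $M>12(n+1)$, a multiple of $\xi+L/2$ is therefore free on the general fibre.

If a space $U$ of forms of degree $j$ in $n$ variables has no base point, then $U^i$ multiplied by all forms of degree $nj$ gives all forms of degree $(i+n)j$. The forms of degree $nj$ are generated after a fixed twist, which the remaining multiple of $L/2$ absorbs for large $i$.
\end{proof}

Theorem (\ref{main}) rests on three propositions.

\begin{proposition}\label{cusp}
A sequence of ample classes $\alpha$ on $X$ with $s_n(\alpha)/s_1(\alpha)\to\infty$ has a tame subsequence.
\end{proposition}

A \emph{balanced sequence} is a sequence of contractions $V$ with ample $\Q$-divisors $\beta$, such that $\beta^n\gtrsim1$ and $w(\beta)\lesssim1$. Then all $s_j(\beta)\asymp1$. We also write $\beta$ for its pullback to $X$. We say that \emph{the tangent bundle is short} if there are integers $N\to\infty$ with
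$$\limsup_m\, m^{1-2n}\,h^0\big(V^{\rm reg},\Sym^{mN}T_V(m\beta)\big)\gtrsim N^{n-1}.$$

\begin{proposition}\label{flat}
Let $H$ be ample and let $x$ be a nef class of numerical dimension $\nu$, with $0<\nu<n$ and $\nu\ne n/2$. Suppose that $s_n(x+tH)/s_1(x+tH)$ is bounded as $t\to0$. Then there are a sequence $t\to0$ and a balanced sequence $(V,\beta)$ with short tangent bundle, such that $\beta\ge t^{-(n-\nu)/n}(x+tH)$.
\end{proposition}

\begin{proposition}\label{split}
Let $(V,\beta)$ be a balanced sequence with short tangent bundle. Then $X$ has a fibration or is birational to a torus quotient. Moreover, a subsequence of the classes $\beta$ is bounded modulo $\Gamma$.
\end{proposition}

\section{Proof of Proposition (\ref{cusp}).}

We begin with the base of a fibration $f$. Let $\Gamma_f\subset\Bir(X)$ be its stabilizer and let $\cF$ be its foliation.

\begin{lemma}\label{base}
The fibration has a model $f:X'\to Y$ with the following properties.
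\begin{enumerate}
\item $Y$ is $\Q$-factorial, and no divisor of $X'$ has image of codimension at least two.
\item $K_\cF$ is $\Q$-effective.
\item $\Gamma_f$ acts on $N^1(Y)$. Let $\psi$ be an integral form that is positive on the non-zero pseudo-effective classes. Then
$$\Sigma=\{b\in\Eff(Y)\mid\psi(b)\le\psi(\gamma b)\text{ for all }\gamma\in\Gamma_f\}$$
is spanned by finitely many effective divisors, and $\Gamma_f\Sigma=\Eff(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a model with $\rho(Y)$ maximal. The relative ample model of a vertical divisor $v$ is then $Y$ itself. So $v=f^*b+N$, where $b$ is $\Q$-Cartier and $N$ is effective and contains no full fibre over a divisor. Taking for $v$ the negative of an exceptional divisor gives a contradiction. Taking the preimage of a prime divisor shows that this divisor is $\Q$-Cartier. This proves (1).

By \cite{Am05}, there is a klt boundary $\Delta\sim_\Q-K_Y$ that dominates the discriminant. Then $f^*\Delta$ dominates the ramification divisor, which gives (2).

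By (1), $\Gamma_f$ acts on $Y$ by isomorphisms in codimension one. The base $Y$ is rationally connected \cite{KL09}. By \cite[Theorem 1.3]{Xu26}, $(Y,\Delta)$ satisfies the movable cone conjecture, and hence its effective version \cite{GLSW24}. Thus $\Eff(Y)$ is covered by the translates of a rational polyhedral subcone under the pseudo-automorphisms $\gamma$ of $(Y,\Delta)$.

Fix a very ample $A$ on $Y$ and an ample $H$ on $X$. For each such $\gamma$, take a model of $\gamma\circ f$ on which $H$ is relatively ample. These models have the same polarized base and the same fibre volume. By \cite{JJZ25}, such $K$-trivial fibrations, together with the pullback of $A$, are log bounded in codimension one.

By Lemma (\ref{finite}), the classes $f^*\gamma^*A$ lie in finitely many $\Gamma$-orbits. A map that identifies two of them belongs to $\Gamma_f$. The stabilizer of $A$ acts finitely on $N^1(Y)$, so on this space the maps $\gamma$ lie in finitely many cosets of $\Gamma_f$. Now (3) follows from \cite[4.1, 4.14]{Lo14}.
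\end{proof}

The next lemma is a form of the results of \cite{Li23}. It holds for any model of the fibration.

\begin{lemma}\label{relative}
There is a cone $\Pi$, spanned by finitely many effective divisors that are non-zero on $X'_\eta$, with the following property. Every big movable class is $\Bir(X'/Y)$-equivalent to $\pi+v$, where $\pi\in\Pi$, $\pi_\eta\in\Pi_\eta$ and $v$ is a vertical $\R$-divisor.
\end{lemma}

\begin{proof}
By (B), we may write the class modulo vertical divisors as $\sum\lambda_jD_j+u$. Here $\lambda_j\ge0$, the $D_j$ are the closures of generators of $\Pi_\eta$, and $u\in{\rm Pic}^0(X'_\eta)\otimes\R$.

Let $J=\Aut^0(X'_\eta)$. Translation by a rational point $a$ of $J$ adds to $D_j$ a class $\varphi_j(a)$ that is linear in $a$. Since $\sum\lambda_jD_j$ is big on $X'_\eta$, the map $\sum\lambda_j\varphi_j$ is an $\R$-isogeny from $J$ to the Picard variety. So $u=\sum\lambda_j\varphi_j(a)$ for some $a$ in the finite dimensional space $J(\mathbf C(Y))\otimes\R$.

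After a translation, $a$ lies in a fixed lattice parallelepiped. Then $D_j+\varphi_j(a)$ is a convex combination of finitely many fixed translates of $D_j$.
\end{proof}

\begin{lemma}\label{leaf}
Let $\cG$ be a non-trivial foliation with algebraic leaves on a contraction $V$, and let $G$ be the normalization of the closure of a very general leaf. Suppose that $K_\cG\le\eta\alpha$ with $\alpha$ ample. Then $2\eta\alpha|_G-K_G$ is effective up to $\R$-linear equivalence. If $\eta\,w(\alpha|_G)\to0$ along a sequence, then $\cG$ is eventually the foliation of a fibration.
\end{lemma}

\begin{proof}
The difference $K_\cG|_G-K_G$ is $\Q$-effective \cite[Section 3]{AD14}, which gives the first assertion.

A resolution of $G$ has $\kappa\ge0$. Any rational map from $X$ whose fibres have $\kappa=0$ is the Iitaka map of a movable divisor, so it is a fibration by abundance.

Suppose that $\kappa>0$. The Iitaka fibres of the leaves are then points or fibres of a fibration. By (A), they are birational to the members of finitely many families. The effective Iitaka theorem \cite[Theorem 1.2]{BZ16} now gives a bounded $m$ such that $mK_G$ moves. Hence $2\eta\,w(\alpha|_G)\ge1/m$, a contradiction.
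\end{proof}

For a balanced sequence $(V,\beta)$, we call a sequence of effective integral divisors $E$ \emph{small} if $\beta^{n-1}\cdot E\to0$.

\begin{lemma}\label{small}
A small divisor eventually has Iitaka dimension zero.
\end{lemma}

\begin{proof}
Suppose not. Add to the strict transform of $E$ all divisors contracted by $X\dashrightarrow V$, and call the result $E'$. It suffices to show that a bounded multiple of $E'$ moves, since this contradicts (\ref{sesh}).

By \cite[Corollary 1.4]{Bi23}, applied on a minimal model, a bounded multiple of any big integral divisor on a fixed klt Calabi-Yau pair is birational. This settles the case where $E'$ is big.

Otherwise, by (A), the Iitaka fibration of $E'$ may be taken to be a fixed $f$ as in Lemma (\ref{base}). Let $D$ be the sum of the prime divisors of $Y$ whose whole preimage lies in $E'$. It is big, and $f^*D$ is contained in a bounded multiple of $E'$. Apply the same result to $D$.
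\end{proof}

\begin{proof}[Proof of Proposition (\ref{cusp})]
Let $k$ be maximal with $s_k\lesssim s_1$. Let $\cF$ be the foliation of Lemma (\ref{gap}), and let $G$ be its normalized leaf. Part (3) of that lemma, applied to test curves, gives $K_\cF\lesssim\alpha/s_{k+1}$. Part (2) and (\ref{sesh}) give $w(\alpha|_G)\lesssim s_k$. By Lemma (\ref{leaf}), $\cF$ comes from a fibration.

By (A), after applying elements of $\Gamma$, this is a fixed $f:X'\to Y$ as in Lemma (\ref{base}). Scale $\alpha$ so that $w(\alpha_\eta)=1$. Width and norm are comparable on $\Pi_\eta$, since its generators move. So $\alpha_\eta$ is bounded modulo $\Bir(X'_\eta)$.

\emph{Step 1. We have $s_{k+1}\to\infty$.} Let $F$ be the fibre of $f$ that corresponds to $G$. On a common resolution, the pullback of $\alpha|_F$ equals that of $\alpha|_G$ plus an effective divisor $\sum m_EE$ that is exceptional over $F$.

Log canonical thresholds of divisors of bounded degree on $F$ are bounded below. Thus $m_E\lesssim a(E,F)+1\le2a(E,F)$, because the discrepancies are positive integers. So the trace of $\sum m_EE$ on $G$ is at most a bounded multiple of $K_G$. Lemma (\ref{leaf}) now gives
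$$1=w(\alpha|_F)\lesssim(1+1/s_{k+1})\,w(\alpha|_G)\lesssim s_k+o(1).$$
Hence $s_k\gtrsim1$ and $s_{k+1}\to\infty$.

\emph{Step 2. Reduction along the fibres.} Every class in $\Gamma_f\alpha$ is $\Bir(X'/Y)$-equivalent to a class $\pi+v$ as in Lemma (\ref{relative}), with $\pi$ bounded. Write $v=f^*b+e$, where $e$ is effective, is supported on the finitely many reducible fibres in codimension one, and contains none of them entirely.

A movable class is non-negative on general complete intersection curves in the components of these fibres. By Zariski's lemma, applied to a general surface section over a curve in $Y$, the divisor $e$ is bounded. Enlarge $\Pi$ and absorb $e$ into $\pi$. We call the resulting expression $\pi+f^*b$ \emph{reduced}.

There is a fixed ample $A$ on $Y$ such that $c+A$ is big whenever $\pi+f^*c\ge0$ for one of these bounded $\pi$. To see this, intersect with $k$ ample divisors and push forward to $Y$.

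Choose a reduced expression $\pi+f^*b$ in $\Gamma_f\alpha$ for which $\psi(b)$ is within $1$ of its infimum. For $\gamma\in\Gamma_f$, let $\pi'+f^*b'$ be a reduced expression obtained from $\gamma(\pi+f^*b)$. Since $\pi'$ is effective, $\pi+f^*(b-\gamma^{-1}b')\ge0$. Hence
\begin{equation}\label{red}
b'\le\gamma(b+A),\qquad \psi(\gamma(b+A))\ge\psi(b)-1 .
\end{equation}

\emph{Step 3. Reduction along the base.} Write $b+A=\gamma\sum b_jD_j$, where $b_j\ge0$ and the $D_j$ are integral generators of $\Sigma$. By (\ref{red}), the sum $\sum b_j(\psi(\gamma D_j)-\psi(D_j))$ is bounded. Each bracket is a non-negative integer. Let $D$ be the sum of those $D_j$ with $b_j\to\infty$. Then $\psi(\gamma D)=\psi(D)$ eventually.

Suppose that $D$ is not big. Its good minimal model gives a fixed covering family of curves $C$ on $X'$, not contracted by $f$, with $f^*D\cdot C=0$. By (\ref{red}) for $\gamma^{-1}$, some class in $\Gamma_f\alpha$ has bounded degree on $C$. This contradicts Step 1 and Lemma (\ref{gap})(1).

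So $D$ is big. Then $\gamma$ takes finitely many values on $N^1(Y)$, and we may assume that it is constant. Choose $M$ such that $M\gamma D-A$ is effective. Eventually $b$ lies in the cone spanned by this class and the $\gamma D_j$. Thus $\pi+f^*b$ lies in a fixed cone spanned by finitely many effective divisors.
\end{proof}

\section{Proof of Proposition (\ref{flat}).}

Put $\sigma=\sigma(t)=t^{(n-\nu)/n}$. By hypothesis, $(x+tH)/\sigma$ is balanced as $t\to0$. Call a prime divisor \emph{null} if $x^\nu$ is numerically zero on it. A fixed sum of null divisors has degree $O(\sigma)$ with respect to $(x+tH)/\sigma$, so it has Iitaka dimension zero by Lemma (\ref{small}). Therefore the null divisors of $X$ are linearly independent, and finite in number.

\begin{lemma}\label{model}
There is a $\Q$-factorial dlt pair $(Y,B)$, birational to $X$, with the following properties.
\begin{enumerate}
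\item The class $x$ descends to a nef class on $Y$, and $B$ is the sum of the null divisors of $Y$. Only null divisors are extracted or contracted.
\item $K_Y+B$ is $\Q$-linearly equivalent to an effective divisor supported on $B$.
\item For $h$ ample and $\delta>0$, the class $K_Y+B+ax+\delta h$ is pseudo-effective on each component of $B$ for all large $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
A dlt modification of $X$ along the sum of its null divisors satisfies (1) and (2). Suppose that (3) fails for some $\delta$ and a component $B_0$. Run the $(K_Y+B+\delta h)$-minimal model program with scaling of $h$, using only $x$-trivial extremal rays. It preserves (1), (2) and the dlt condition. It terminates, as does every such program with big boundary \cite{Ha26}.

At the end there are finitely many negative extremal rays, and $x$ is positive on all of them. So $K+B+\delta h+ax$ is nef for large $a$. Hence $B_0$ has been contracted. Repeat this with a new ample class. The number of components of $B$ drops each time.
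\end{proof}

In codimension two, $(Y,B)$ is locally a finite quotient of a normal crossing pair. So there is a finite normal cover $\widehat Y\to Y$ on which the reflexive pullback $\cE$ of $\Omega_Y(\log B)$ is locally free in codimension two. We divide all numbers computed on $\widehat Y$ by the degree of this cover. Write $c_1=K_Y+B$ and $c_2=c_2(\cE)$, and let $\cT_k$ be the reflexive hull of $\Sym^k\cE^\vee$.

Fix a sufficiently ample $h$ on $Y$. Symmetric differentials on the smooth variety $X$ are regular on every model. So Lemma (\ref{jets}) gives a constant $M$ such that, for all small $t$,
\begin{equation}\label{gen}
\cE\otimes L_t\text{ is generically generated},\qquad L_t=M(x+th)/\sigma(t).
\end{equation}
This is meant after taking symmetric powers and an arbitrarily small ample perturbation.

The orbifold cotangent sheaf of a log canonical pair with pseudo-effective log canonical divisor is generically semipositive \cite[Theorem 2.1]{CP15}. In particular this applies to $\cE$.

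Choose rational classes $x_\epsilon\to x$ with $x_\epsilon-x$ ample. For a monomial $u=x^ih^j$, let $Y_u\subset\widehat Y$ be a very general complete intersection of $i$ members of $|mx_\epsilon|$ and $j$ members of $|mh|$. Here $m=m(\epsilon)$ is large enough for the Mehta-Ramanathan theorem on $\widehat Y$ and on the divisors over $B$. For $d=\dim Y_u\ge2$ and rational $a\ge0$, $\delta>0$, put $L=ax_\epsilon+\delta h$ and
$$E_u(a,\delta)=\limsup_{\epsilon\to0}\ \limsup_k\ \frac{d!\;h^1(Y_u,\cT_k(-kL))}{{\rm rank}(\cT_k)\,k^d\,m^{n-d}},$$
where $k$ is sufficiently divisible.

When $d=2$, duality lets us use $\Sym^k\cE(kL)$ instead. Its normalized Euler characteristic is
$$\chi=\Big(L^2+\frac2nc_1L+\frac{2(c_1^2-c_2)}{n(n+1)}\Big)u,$$
and its $h^2$ vanishes asymptotically. Restrict to curves in multiples of $|L|$. This bounds the normalized $h^0$ by the mean of $(L^2u+\mu)^2/(L^2u)$, where the normalized slopes $\mu$ lie in $[0,c_1Lu]$ and have mean $c_1Lu/n$. Hence, in the limit $\epsilon\to0$,
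\begin{equation}\label{RR}
-\chi\le E_u(a,\delta)\le\frac{(c_1Lu)^2}{L^2u}-\frac{2(c_1^2-c_2)u}{n(n+1)} .
\end{equation}

\begin{lemma}\label{Eu}
\begin{enumerate}
\item The functions $E_u$ are bounded and non-increasing. They vanish for $\delta\ge\delta_0$, where $\delta_0$ is fixed. If $d\ge3$ and $a',\delta'\ge0$, then
$$E_u(a,\delta)\le E_u(a+a',\delta+\delta')+na'E_{ux}(a,\delta)+n\delta'E_{uh}(a,\delta).$$
\item If $d=2$ and $i<\nu$, then for each $\delta>0$ we have $E_u(a,\delta)=0$ for large $a$.
\item Let $d=2$. If $i\ge\nu$, or if $i=\nu-1$ and $\nu>n/2$, then $E_u(a,\delta)=0$ for all $a,\delta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By generic semipositivity, $\cT_k(-kL)$ has no section on any $Y_u$ of positive dimension. The restriction sequences therefore give monotonicity and the inequality.

Choose $\delta_0$ such that $\cE\otimes\delta_0h$ is ample on all the surfaces. For $\delta\ge\delta_0$, Fujita vanishing and duality give $H^1=0$ on these surfaces, also after further negative twists by $h$. The Enriques-Severi lemma extends this vanishing to higher dimensions. Boundedness follows from (\ref{RR}) with $a=0$, and then by induction on $d$.

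(2) We show that $\cE\otimes L$ is nef on $Y_u$; replacing $\delta$ by $\delta/2$ then gives ampleness and vanishing. By (\ref{gen}) for one small $t$, we need only consider the curves $C$ cut out on $Y_u$ by a fixed finite set of prime divisors.

If such a divisor is not null, then $x\cdot C\gtrsim h\cdot C$ uniformly in $\epsilon$, because $i<\nu$. Since $\cE\otimes\delta_0h$ is nef, a large $a$ suffices.

Suppose that the divisor lies over a component $B_0$ of $B$. In codimension one on it, $\cE$ is an extension of $\cO$ by the orbifold cotangent sheaf of $(B_0,{\rm Diff})$. Add to the different a general $\Q$-divisor with small coefficients in the class $L$. By Lemma (\ref{model})(3), the new log canonical class is pseudo-effective, so the new cotangent sheaf is generically semipositive. It contains the old one, and their determinants differ by $L$. Hence $\mu_{\min}(\cE|_C)\ge-L\cdot C$.

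(3) We first prove that $(c_1^2-c_2)u\ge0$. For $i>\nu$ this number is zero. For the other cases we need an estimate. Let $A$ be a multiple of $x$ or of $h$, and suppose that $L-L_t$ is ample. Then
\begin{equation}\label{loss}
E_u(L)\le E_u(L+A)+2(L_t+c_1/n)Au .
\end{equation}
To see this, choose sections of $\Sym^k\cE(kL_t)$ that form a basis at the generic point, and multiply them by the sections of $k(L-L_t)$. Restrict to a general curve $C$ in a multiple of $|A|$ on the surface. The products remain independent. So the cokernel of the restriction of $H^0(\Sym^k\cE(kL))$ to $C$ has dimension at most ${\rm rank}(\cT_k)\big(k(L_t+c_1/n)\cdot C+o(k)\big)$. Summing over the restriction sequences from $L$ to $L+A$ gives (\ref{loss}).

Now take $L=2L_t$ and let $t\to0$.

If $i=\nu$, take $A=\delta_0h$. Since $c_1hu=0$, we get $E_u(L)\lesssim t/\sigma\to0$. Also $L^2u\to0$ and $c_1Lu=0$.

If $i=\nu-1$, repeatedly double the coefficient $a$ of $x$. At each step use (\ref{loss}) with $L_{t'}$, where $M/\sigma(t')=a/2$. Since $c_1xu=0$ and $x^2u=0$, this step costs
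$$O\big(a\,t'/\sigma(t')\big)=O\big(a^{2-n/(n-\nu)}\big).$$
The exponent is negative because $\nu>n/2$. By (2), the function $E_u$ vanishes after finitely many steps. Summing the geometric series gives $E_u(L)\lesssim t/\sigma^2\to0$. Again $L^2u\to0$ and $c_1Lu\to0$.

In both cases, the left half of (\ref{RR}) gives $(c_1^2-c_2)u\ge0$. Now use the right half. For $i\ge\nu$, its first term is at most a constant times $c_1Lu/\delta$, which tends to zero with $\epsilon$. For $i=\nu-1$, it is $O(\delta/a)$. Let $\delta\to0$ and use monotonicity.
\end{proof}

\begin{proof}[Proof of Proposition (\ref{flat})]
Let $u=x^ih^j$ with $d\ge2$. Apply Lemma (\ref{Eu})(1) in the direction $h$, and parts (2) and (3) to the surface $uh^{d-2}$. This shows that $E_u(a,\delta)=0$ for large $a$. Then apply part (1) in the direction $x$. By induction on $d$, the function $E_u$ vanishes for all $a,\delta>0$ whenever the surface $ux^{d-2}$ is covered by part (3).

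Fix an integer $N$, put $\lambda=N\sigma$, and perturb $t$ and $\lambda$ to rational values. We claim that, uniformly in $a,\delta>0$,
\begin{equation}\label{err}
t^j\lambda^dE_u=o(t^{n-\nu}).
\end{equation}
If $\nu>n/2$, then $E_u=0$ unless $j\ge n-\nu$, and $\lambda\to0$. If $\nu<n/2$, then $E_u=0$ unless $j\ge n-\nu-1$, and $\lambda^2=o(t)$. This proves the claim.

Put $\alpha=x_\epsilon+th$, with $\epsilon$ sufficiently small in terms of $t$. Take a very general flag in $\widehat Y$ cut out by a high multiple of $\alpha$. Consider the sheaves $\cT_{\lambda k}(kv\alpha)$ for rational $v$. We normalize their cohomology as before, using the rank, $k^d$ and the multiple of $\alpha$.

Each hypersurface of the flag specializes to a union of very general members of $|mx_\epsilon|$ and $|mh|$. These unions still form a regular sequence on each sheaf, so semicontinuity applies. By (\ref{err}), for $v<0$ the normalized $h^1$ is $o(\alpha^n)$ on every member of the flag of dimension at least two.

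Since $c_1$ is supported on null divisors, $c_1\alpha^{n-1}\lesssim\alpha^n$. So on the curve of the flag, all normalized slopes are $(v+O(\lambda))\alpha^n$. Start with $v=-\lambda$ and increase $v$ to $1$. Throughout this range, the normalized $h^1$ on the curve is $o(\alpha^n)$. By the restriction sequences, the same holds on each member of the flag.

The same sequences show that the cokernels of restriction on $H^0$ have total normalized dimension $o(\alpha^n)$. Summing along the flag, we find that the normalized $h^0$ of $\cT_{\lambda k}(k\alpha)$ on $\widehat Y$ is at least $(1-o(1))\alpha^n$.

Volumes on the projectivized tangent bundle are multiplicative under the finite cover, so this estimate descends to $Y^{\rm reg}$. Regard the sections as rational tensors on $X$. Their poles lie on the sum $B_X$ of the null divisors and have order $O(\lambda k)$. Thus, for a fixed $M$, the class
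$$\beta_0=(x+MtH)/\sigma+MNB_X$$
satisfies the inequality in the definition of shortness.

Let $N\to\infty$ slowly as $t\to0$, so that in particular $N\sigma\to0$. The degree of $\beta_0$ with respect to $(x+tH)/\sigma$ is then bounded, so $w(\beta_0)\lesssim1$ by (\ref{sesh}). Take for $V$ a minimal model of $\beta_0$, and for $\beta$ a slightly larger ample rational class on $V$.
\end{proof}

\section{Proof of Proposition (\ref{split}).}

We use the decomposition theorem and the Bochner principle for canonical $K$-trivial varieties \cite{GGK19, HP19}. Such a variety has a Galois quasi-\'etale cover $A\times\prod V_j$. Here $A$ is abelian, and each $V_j$ has holonomy ${\rm SU}$ or ${\rm Sp}$ in its standard representation. The tangent sheaf is polystable, and the regular tensors on the smooth locus are the holonomy invariants.

Call a contraction \emph{split} if it is a torus quotient or its tangent sheaf is decomposable. If a split contraction is not a torus quotient, then the factors of its cover give a fibration of $X$.

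\begin{lemma}\label{bounded}
Let $(V,\beta)$ be balanced. Suppose that contracting a small divisor gives a split variety $V'$. Then a subsequence of the $\beta$ is bounded modulo $\Gamma$.
\end{lemma}

\begin{proof}
If $V'$ is not a torus quotient, we first modify it. Write its cover as a Galois invariant product $V_1\times V_2$, where $V_2$ has no abelian factor. Let $f$ be the fibration given by the first projection, with foliation $\cG$. The effective divisor $K_\cG$ on $X$ is contracted on $V'$.

Replace $V'$ by the contraction of just this divisor. By polystability, $\cG$ is still a direct summand, and its complement is unique. So the new $V'$ has the same kind of product structure. By (A), we may assume that $f$ and $V'$ are fixed. In either case, the divisors contracted by $X\dashrightarrow V'$ have small total trace on $V$.

Let $\beta'$ be the trace of $\beta$ on $V'$, and put $w=w(\beta')$. The positive part of its pullback to $X$ is $\beta^+=\beta+\sum m_jE_j$, where $m_j\ge0$ and the $E_j$ are contracted on $V'$. We claim that
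\begin{equation}\label{norm}
\|g\beta^+\|\lesssim w\quad\text{for some }g\in\Gamma .
\end{equation}
Granting this, we have $m_j\lesssim w$. Then (\ref{sesh}) gives $w\lesssim\beta^{n-1}\cdot\beta^+\lesssim1+o(w)$. So $w$ is bounded, and the lemma follows from $\beta\le\beta^+$.

In the product case, $N^1(V')$ is the direct sum of the spaces pulled back from the two bases, and $\Gamma_f$ preserves this decomposition. Both components of $\beta'$ are movable, of width at most $w$. Norm and width are comparable on the movable part of the cone $\Sigma$ of Lemma (\ref{base}). So an element of $\Gamma_f$ makes the first component $O(w)$.

The second summand injects into $N^1$ of the generic fibre of $f$, which covers the second base with fixed degree. By (B), an element of $\Bir(X'_\eta)$ makes the second component $O(w)$ without changing the first. This proves (\ref{norm}) in the product case.

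Now let $V'=A/G$. We may assume that $G$ contains no translation. Then $G\subset{\rm GL}(2n,\mathbf Z)$ lies in one of finitely many conjugacy classes. Since $h^{2,0}(X)=0$, every class in $H^2(A,\R)^G$ has type $(1,1)$. So the invariant ample cone is a connected component of the set of non-degenerate invariant forms, and there are finitely many possibilities for it.

Each such cone is covered by the translates of a rational polyhedral cone under a group of lattice automorphisms \cite{PS12, Ga25}. Hence on $A$ we have $\beta'=\sum a_jD_j$, where the $D_j$ are non-zero, integral, invariant and nef, and $L=\sum D_j$ has bounded volume. Translating $D_j$ through a point shows that $a_j\lesssim w$. Thus $\beta'\lesssim wL$. A bounded multiple of $L$ descends to $V'$, and Lemma (\ref{finite}) gives (\ref{norm}).
\end{proof}

For the rest of this section, \emph{we assume that no contraction of a small divisor is split, along any subsequence}. We shall contradict the shortness of the tangent bundle. By Lemma (\ref{bounded}), this will prove the proposition.

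We treat two sheaves $\cE$ on $V^{\rm reg}$ at once. One is $T_V$, with $N$ replaced by about $N/2$. The other is $\cO(D)$, where $D$ is an integral divisor with $\beta\pm2ND$ big and $N\to\infty$. Let $r$ be the rank of $\cE$. Put
$$W=\mathbf P(\cE),\quad L_W=N\xi+\beta,\qquad Z=\mathbf P(\cE_1\oplus\cE_2),\quad L_Z=N\zeta+\beta_1+\beta_2 .$$
Here $Z$ lies over $V^{\rm reg}\times V^{\rm reg}$, subscripts denote the two pullbacks, and $\xi$, $\zeta$ are the tautological classes. Put $d=\dim W=n+r-1$. Then $\dim Z=2d+1$ and
$$H^0(mL_Z)=\bigoplus_{i+j=mN}H^0(i\xi+m\beta)\otimes H^0(j\xi+m\beta).$$
We regard these as complete linear systems on smooth compactifications. To do so we add a large multiple of the divisors over the singular locus \cite[III.5.10]{Na04}. Enlarging this multiple changes no linear system.

Let $L$ be $L_W$ or $L_Z$, and let $P=\mathbf P^e$ be a fibre of the corresponding bundle. Shortness and the displayed sum give $\vol(L)\gtrsim N^e$. Conversely, a subsheaf of rank $R$ of $\Sym^{mN}\cE(m\beta)$ has $O(Rm^n)$ sections for large $m$. This follows by restriction to a flag cut out by a multiple of $\beta$, since the slopes on its curve $C$ are $O(m\beta\cdot C)$. The same count works on $V\times V$.

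Hence $\vol(L)\asymp N^e$. Moreover, let $A$ be nef on a higher model, with $L-A$ effective and $\vol(A)\asymp\vol(L)$. Applying the count to the subsheaves generated by $|mA|$ gives $\vol(A|_P)\gtrsim N^e$. As $w(A|_P)\le N$, (\ref{AI}) gives
\begin{equation}\label{vertical}
s_1(A|_P)\gtrsim N .
\end{equation}

\begin{lemma}\label{frob}
We have $s_1(L_Z)\lesssim w(L_W)$.
\end{lemma}

\begin{proof}
Put $w=w(L_W)$. Fix $0<s<s_1(L_Z)$ and put $\lambda=(2d+1)/s$. We show that $\lambda w\gtrsim1$. Choose the following data in characteristic zero:
\begin{itemize}
\item an integer $m_0$ such that $m_0L_Z$ separates jets of order at least $sm_0$ at a general point $z$;
\item a covering family of curves on the blow-up of a very general point $o\in W$, whose $L_W$-degree is less than $2w$ times their multiplicity at $o$ \cite{BDPP13};
\item a general flag in $V$ cut out by a multiple of $\beta$, ending in a test curve $C$.
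\end{itemize}
Over $C$ the bundle $T_W$ is nef, and so is $\xi$ when $\cE=T_V$. Make them ample by an arbitrarily small twist. Reduce all these data modulo a large prime $p$, and put $q=p^d$.

Let $m$ be the first multiple of $m_0$ above $\lambda p$. Then $H^0(mL_Z)$ surjects onto $\cO_Z/\mathfrak m_z^{[p]}$. Near $z$, the variety $Z$ is a $\mathbf G_m$-torsor over $W\times W$. So this quotient is graded by the weight modulo $p$, and each graded piece is the Frobenius neighbourhood of the image of $z$ in $W\times W$. We use the piece $i\equiv0\pmod p$.

Write $mN=pc+j_0$ with $0\le j_0<p$. Let $\Phi$ be the Frobenius of $W$, and put
$$\mathcal A=\Phi_*\cO(m\beta),\qquad\mathcal B=\Phi_*\cO(j_0\xi+m\beta).$$
We obtain $q^2$ sections of the bundles $\mathcal A(a\xi)\boxtimes\mathcal B((c-a)\xi)$, with $0\le a\le c$, whose determinant is non-zero. This determinant is a section of a line bundle $M_1\boxtimes M_2$.

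Recall that $c_1(\Phi_*L')/q=L'/p+(p-1)K_W/2p$. The class $K_W$ is $-r\xi$ when $\cE=T_V$, and it is zero when $r=1$. Thus $M_i/q^2=(m/p)(\beta+N_i\xi)$ with $0\le N_i\le N$, apart from bounded boundary terms, which we absorb in $\beta$. Here $N_i\ge0$ because $M_i$ has a section. Since $\beta+N'\xi$ is big for $0\le N'\le2N$, we get
\begin{equation}\label{det}
M_i\le4\lambda q^2L_W .
\end{equation}

On the diagonal, all our sections belong to the single bundle $\mathcal A\otimes\mathcal B(c\xi)$. Its sections are those of $\Phi^*\mathcal A(mN\xi+m\beta)$. This bundle has rank $q$. It is filtered by the sheaves $T^l(\Omega_W)(mN\xi+2m\beta)$ with $l\le dp$, where $T^l(\Omega_W)\subset\Omega_W^{\otimes l}$ is the truncated symmetric power.

Restrict successively to the preimages of the members of the flag, and then to a fibre $P$. By the ampleness arranged over $C$, only $O(m^n)$ of the resulting twists can contribute. On $P$ the bundle $T_W$ is nef, so each twist contributes $O(q(mN)^{r-1})$. In total,
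$$h^0(\mathcal A\otimes\mathcal B(c\xi))\lesssim q\,m^dN^{r-1}\lesssim q^2(\lambda w)^d .$$

If $\lambda w$ is small, our sections therefore have rank at most $q^2/2$ along the diagonal. Then the determinant vanishes there to order at least $q^2/2$. Hence one of the $M_i$ has a section of order at least $q^2/4$ at $o$. Intersecting with the chosen curves and using (\ref{det}) gives $1/4\le8\lambda w$.
\end{proof}

Put $\theta=N^{(r-1)/d}$, so that $\vol(L_W)\asymp\theta^d$ and $1\le\theta=o(N)$. If $w(L_W)/\theta\to\infty$, then $L_W$ has a gap $s_{k+1}/\theta\to\infty$ with $s_k\lesssim\theta$. Otherwise $s_1(L_Z)\lesssim\theta$ by Lemma (\ref{frob}), while $\vol(L_Z)\asymp\theta^{2d}N$. So $L_Z$ has such a gap.

In either case, Lemma (\ref{gap}) gives a non-trivial foliation $\cF$. For $A$ as in (\ref{vertical}), its leaves satisfy
\begin{equation}\label{leafvol}
A^k\cdot F\lesssim\theta^k .
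\end{equation}
In particular, they are not contained in the fibres $P$. On $Z$, the foliation is invariant under $\mathbf G_m$ and under the exchange of the two factors.

\begin{lemma}\label{line}
If $D$ is integral and $\beta\pm2ND$ is big with $N\to\infty$, then $D$ is torsion outside a small divisor.
\end{lemma}

\begin{proof}
Here $\theta=1$ and $w(L_W)\lesssim1$, so $\cF$ lives on $Z$. Take $A=A_0+(\beta_1+\beta_2)/4$, where $A_0$ is a Fujita approximation of the rest of $L_Z$. If the leaves were ruled by the fibres $P$, then (\ref{vertical}) and (\ref{sesh}) would give $A^k\cdot F\gtrsim N$.

So by (\ref{leafvol}), the leaves map generically finitely onto the leaves of a foliation $\cF'$ on $V\times V$, and the latter have bounded volume. Let $R$ be the divisor on $V\times V$ over which $\cF\to\cF'$ degenerates on the torsor.

Let $C$ be a test curve and let $y$ be a very general point. Apply Lemma (\ref{gap})(3) to general curves in the ruled surface over $C\times\{y\}$, whose class is close to a multiple of $\zeta+|D\cdot C|P$. Divide all degrees by the degree over $C$. Then $L_Z$ has degree $O(\beta\cdot C)$, and $\eta\lesssim\beta\cdot C/N$. Also $w(L_Z)\lesssim N$. We obtain
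$$(K_{\cF'}+R)\cdot(C\times\{y\})\le o(1)\,\beta\cdot C .$$

On $V\times\{y\}$ we have $\cF'\subset T_V\oplus\cO^n$. Let $\cG$ be its intersection with $T_V$, and let $\mathcal I$ be its image in $\cO^n$. Both have non-positive degree on test curves. Hence each of $K_\cG$, $-\det\mathcal I$ and $R|_{V\times\{y\}}$ is at most $o(1)\beta$. There are three cases.

Suppose that $0\ne\cG\ne T_V$. The leaves of $\cG$ are fibres of the second projection on the leaves of $\cF'$. The images under this projection have volume bounded below by (\ref{sesh}). So the leaves of $\cG$ have bounded volume, and hence bounded width. By Lemma (\ref{leaf}), $\cG$ is a fibration. By (A) and Lemma (\ref{base})(2), a bounded multiple of $K_\cG$ is a small divisor. Its contraction is split, which is excluded.

Suppose that $\cG=0$. The saturation of $\mathcal I$ is a constant subbundle, since otherwise its Pl\"ucker map would give a small moving divisor. So outside a small divisor, $\cF'$ is the graph of a map from a trivial bundle to $T_V$. By symmetry $\cF'\cap\cO^n=0$, so this map is non-zero. The contraction then has a vector field and is split, which is again excluded.

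Thus $\cG=T_V$. Outside the small divisor $R|_{V\times\{y\}}$, the foliation $\cF$ defines a flat connection on $\cO(D)$ with algebraic leaves. Its monodromy is finite, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition (\ref{split})]
Now take $\cE=T_V$. We treat the case where $\cF$ lives on $Z$. The case of $W$ is the same, with one factor omitted.

Write $\det\cN=a\zeta+D_1+D_2$, using the symmetry. The form that defines $\cF$ gives a non-zero map from $\cO(-D)$ to a tensor bundle on $V^{\rm reg}$. By semistability on test curves, $D\ge0$.

Over $C\times\{y\}$, the class $\zeta$ is nef with top power zero, and $T_Z$ is nef. Apply Lemma (\ref{gap})(3) to complete intersection curves for $\zeta+\epsilon P$, and let $\epsilon\to0$. This gives $D\cdot C\lesssim\beta\cdot C/s_{k+1}$. So $0\le D\le o(1)\beta$. By Lemma (\ref{line}), $D$ becomes torsion on the contraction $V'$ of a small divisor.

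By assumption, $V'$ is not split. So its cover $\prod V_j$ has no abelian factor, and the Galois group permutes the factors transitively. Let $\mathcal P$ be the holonomy frame bundle over the smooth locus of the square of this cover. Its group is a product $G=\prod G_j$ of groups ${\rm SL}$ or ${\rm Sp}$, with standard representations $U_j$. By the Bochner principle, $\mathcal P$ has only constant regular functions.

A covector with all components non-zero defines a smooth dominant map from $\mathcal P$ to the model of $Z$ over $V'\times V'$. The pullback $\widetilde\cF$ of $\cF$ has torsion determinant. Consider the sequence
$$0\to\mathfrak g\otimes\cO\to T_{\mathcal P}\to\big(\textstyle\bigoplus U_j\big)\otimes\cO\to0 .$$
The two graded pieces of $\widetilde\cF$ are subsheaves of trivial bundles. Their dual determinants are effective and have torsion sum. Since all regular functions are constant, both pieces are constant subbundles in codimension one. Write them as $\mathfrak h\otimes\cO$ and $U\otimes\cO$.

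The extension class is the sum of the Atiyah classes of the factors. The class of the $j$-th factor is non-zero. Otherwise its tangent bundle would have a holomorphic connection, its orbifold $c_2$ would vanish, and it would be a torus quotient \cite{LT18}. The Atiyah class of a tangent bundle is symmetric, so its coefficients span a non-zero $G_j$-submodule of
$$\mathfrak g_j^{(1)}=(U_j^\vee\otimes\mathfrak g_j)\cap(\Sym^2U_j^\vee\otimes U_j).$$
This module is irreducible. It consists of the divergence-free quadratic vector fields for ${\rm SL}$, and of the cubic Hamiltonians for ${\rm Sp}$. In both cases, differentiation along any non-zero vector maps it onto $\mathfrak g_j$.

Let $v\in U$ have non-zero $j$-th component. The extension class, evaluated on $v$, has coefficients in $\mathfrak h$. Restricting to a general slice in the $j$-th direction, we conclude that $\mathfrak g_j\subset\mathfrak h$. Involutivity then gives $U_j=\mathfrak g_jv\subset U$.

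Thus $U$ is a sum of some of the $U_j$, and $\mathfrak h$ contains the corresponding $\mathfrak g_j$. The Galois groups and the exchange permute all factors transitively. So either $\cF=T_Z$, or $U=0$ and the leaves lie in the fibres $P$. Both possibilities have been excluded. This contradiction completes the proof.
\end{proof}

\section{Proof of Theorem (\ref{main}), Corollaries (\ref{cor1}), (\ref{cor2}).}

\begin{proof}[Proof of Theorem (\ref{main})]
We first show that every non-zero $x\in\mathfrak D$ is effective. By hypothesis we may assume that $x$ is not big and that $\nu\ne n/2$. Choose an ample $H\in\mathfrak D$, so that $x+tH\in\mathfrak D$.

If $s_n/s_1$ is unbounded along this ray as $t\to0$, then Proposition (\ref{cusp}) gives a tame sequence on it. Otherwise, by Propositions (\ref{flat}) and (\ref{split}), a sequence of the classes $(x+tH)/\sigma$ is bounded modulo $\Gamma$. Their volumes are bounded below. So modulo $\Gamma$ they lie in a compact subset of the big cone, and they are again tame.

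By Lemma (\ref{dirichlet})(2), the sequence lies in a rational polyhedral subcone of $\Nef^e(X)$. This cone is closed, so it contains $x$.

Next we show that the ample part of $\mathfrak D$ lies in a single such cone. There are countably many of these cones, and any two lie in a third. So if the assertion fails, there is a sequence of ample classes $\alpha\in\mathfrak D$, converging to some $x\ne0$, which eventually leaves each of them.

The class $x$ is not big, by Lemma (\ref{dirichlet})(2). It is effective and nef, so $x=f^*b_0$ for a fibration $f:X\to Y$ and an ample $\R$-divisor $b_0$. Fix an ample divisor $A$ on $Y$.

The span of the vertical divisors lies in $\R f^*A$ plus a cone spanned by finitely many effective divisors. By Lemma (\ref{relative}), for suitable numbers $M$ depending on the index, the ample classes $\alpha+Mf^*A$ lie in the $\Bir(X/Y)$-translates of one cone of this kind. That cone meets finitely many translates of the ample cone. After passing to a subsequence, we may therefore replace $\Bir(X/Y)$ by $G=\Aut(X/Y)$ and take the cone inside $\Nef^e(X)$.

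Since $\alpha+Mf^*A\in\mathfrak D(G)$, Lemma (\ref{dirichlet})(1) gives
$$\alpha=\textstyle\sum\lambda_jD_j+f^*b,\qquad\lambda_j\ge0,$$
with fixed semi-ample divisors $D_j$. We include in $f^*b$ those $D_j$ that are pulled back from $Y$. Each remaining $D_j$ is positive on some curve contracted by $f$, so $\lambda_j\to0$. Hence $b\to b_0$, and $b$ eventually lies in a fixed rational polyhedral cone of ample classes. This contradicts the choice of the sequence.

Thus the $\Aut(X)$-translates of a rational polyhedral subcone of $\Nef^e(X)$ cover the ample cone. By \cite[4.1, 4.14]{Lo14}, their union is the convex hull of the rational nef classes, and it has a rational polyhedral fundamental domain. Conversely, every effective nef class is semi-ample, and so lies in this convex hull.
\end{proof}

\begin{proof}[Proof of Corollary (\ref{cor1})]
Irreducible Calabi-Yau varieties of fixed dimension that are fibred in abelian varieties or K3 surfaces are birationally bounded \cite[Theorem A]{EFGMS25}. The proof there bounds the fibration together with its base. So Lemma (\ref{finite}), applied to pullbacks of very ample divisors from the bases, gives (A).

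Condition (B) for K3 surfaces over a function field is proved in \cite{BLL20}. For a torsor under an abelian variety, the reduction theory of \cite{PS12} applies to the endomorphisms defined over the ground field. A congruence subgroup fixes the class of the torsor, and hence acts on it. This gives (B), and Theorem (\ref{main})(1) applies.
\end{proof}

\begin{proof}[Proof of Corollary (\ref{cor2})]
Conditions (A) and (B) are empty. Suppose that $x\ne0$ is nef and not big. The first paragraph of the proof of Proposition (\ref{cusp}) shows that $s_n/s_1$ is bounded along $x+tH$, since otherwise there would be a fibration. As $n$ is odd, Propositions (\ref{flat}) and (\ref{split}) apply and contradict the hypotheses.

So every non-zero nef class is big. The nef cone is locally rational polyhedral inside the big cone \cite[Theorem 5.7]{Ka88}, and therefore it is rational polyhedral. The sum of the primitive generators of its extremal rays is an invariant ample class, so $\Aut(X)$ is finite.

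If $\rho(X)\ge2$, an extremal ray defines a birational morphism that is not an isomorphism. Its exceptional locus is covered by rational curves \cite{Ka91}.
\end{proof}

\end{document}
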